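\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Sh}{Sh}
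\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\re}{Re}

\title{The Hikita isomorphism over the integers\\ for Hilbert schemes and quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

\maketitle

\begin{abstract}
We prove that the integral equivariant cohomology ring of a smooth Nakajima quiver variety is the $B$-algebra of the integral quantized Coulomb branch, for every quiver. In particular, Hikita's description of the cohomology ring of the Hilbert scheme of points in the plane holds over every commutative ring. We also lift the isomorphism to complex cobordism.
\end{abstract}

\section{Introduction}

In \cite{Hi}, Hikita recovered the complex cohomology ring of the Hilbert scheme of points in the plane from a non-reduced subscheme of the symmetric product. His theorem has since been extended to all Nakajima quiver varieties, again with complex coefficients. In this paper we prove both statements over the integers, and hence in every characteristic.

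We begin with Hikita's theorem. The \emph{$B$-algebra} of a $\Z$-graded ring $C$ is
$$B(C)=C_0\Big/\sum_{k>0}C_{-k}C_k.$$
If $C$ is commutative, the grading is a $\mathbb{G}_m$-action on $\Spec C$, and $\Spec B(C)$ is its fixed point scheme. For a commutative ring $R$, put $S^n\mathbb{A}^2_R=\Spec R[x_1,y_1,\ldots,x_n,y_n]^{\fS_n}$. Let $\mathbb{T}=\mathbb{G}_m$ act with weight $1$ on $x_a$ and weight $-1$ on $y_a$.

\begin{thm}[\cite{Hi}]
The graded algebras $H^*(\Hilb^n(\C^2),\C)$ and $\C[(S^n\mathbb{A}^2_\C)^{\mathbb{T}}]$ are isomorphic, where $\deg x_a=\deg y_a=1$.
\end{thm}

Hikita's proof uses that the power sums generate the invariant ring, which fails over $\Z$. There is also no formal reason for a fixed point scheme to be flat over $\Z$: for the flat scheme $xy=pz$, with $p$ a prime, it is $\Spec\Z[z]/(pz)$. Nevertheless, the following holds.

\begin{thm}\label{Hilb}
For every commutative ring $R$ there is an isomorphism of graded $R$-algebras
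$$H^*(\Hilb^n(\C^2),R)\cong R[(S^n\mathbb{A}^2_R)^{\mathbb{T}}].$$
It sends the $k$-th Chern class of the tautological bundle to the elementary symmetric polynomial $e_k(x_1y_1,\ldots,x_ny_n)$. More generally, for $r\geq1$ the same holds for the moduli space of framed torsion free sheaves on $\mathbb{P}^2$ of rank $r$ with $c_2=n$. Here $\mathbb{A}^2_R$ is replaced by the surface $xy=z^r$, with $\deg x=\deg y=r$ and $\deg z=2$, and $x_ay_a$ is replaced by $z_a$.
\end{thm}

This is a special case of a theorem on quiver varieties. Let $Q$ be a finite quiver with vertex set $I$, possibly with loops and multiple arrows, and let $v,w\in\mathbb{N}^I$. As in \cite{CB}, we encode the framing by a new vertex $\infty$ with $v_\infty=1$ and $w_i$ arrows from $\infty$ to $i$. Put $V_i=\C^{v_i}$ and
$$G=\prod_{i\in I}\mathrm{GL}(V_i),\qquad \bN=\bigoplus_{h:i\to j}\mathrm{Hom}(V_i,V_j),$$
where $h$ runs over the arrows of the enlarged quiver. Let $T=F\times\C^\times$, where the torus $F$ scales the summands of $\bN$ with independent weights $\epsilon_h$, and $\hbar$ is the standard character of $\C^\times$. Then $G\times T$ acts on $\bM=\bN\oplus\bN^\vee$, where $\bN^\vee=\bN^*\otimes\C_\hbar$. Let $\mu$ be the moment map of $G$.

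We extend $\theta\in\Z^I$ by $\theta_\infty=-\sum_{i\in I}\theta_iv_i$. A point of $\bM$ is a representation of the doubled quiver. It is semistable (resp.\ stable) if $\theta\cdot\dim\leq0$ (resp.\ $<0$) on its proper nonzero subrepresentations. We call $\theta$ \emph{regular} if every semistable point of $\mu^{-1}(0)$ is stable. In that case $X=\mu^{-1}(0)^{st}/G$ is a smooth, possibly empty, Nakajima variety, with Kirwan map
$$\kappa:\Lambda:=H^*_{G\times T}(\pt,\Z)\longrightarrow H^*_T(X,\Z).$$

Let $\cA\supset\Lambda$ be the quantized Coulomb branch algebra of $(G,\bN)$ with flavor torus $F$ \cite{BFN1}, formed with integral homology. It is graded by $\pi_1(G)=\Z^I$, and hence by $\Z$ through $\theta$. We write $B^\theta(\cA)$ for the corresponding $B$-algebra. Our main result is the following.

\begin{thm}\label{Main}
Let $\theta$ be regular. Then $\kappa$ and the natural map $\Lambda\to B^\theta(\cA)$ are surjective and have the same kernel. Hence there is an isomorphism of graded $\Lambda$-algebras
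$$H^*_T(X,\Z)\cong B^\theta(\cA).$$
Both sides are free of finite rank over $H^*_T(\pt,\Z)$. The same holds with $\Z$ replaced by any commutative ring and $T$ by any torus mapping to $T$.
\end{thm}

With complex coefficients this is the Hikita--Nakajima conjecture; see \cite[Conjecture 2.1]{DK}. Cases of it were proved in \cite{KTWWY,KrS,DK}, and quantum refinements in \cite{DKK}. The preprint \cite{OA} proves it over $\C$ at $\hbar=0$ for all quivers and all regular $\theta$. Varagnolo and Vasserot \cite{VV} construct a surjective comparison map over $\C$ with $\hbar$ present, and reduce its injectivity to a dimension bound of the kind supplied by \cite{OA}. Integral results on the related comparison with centers of cyclotomic quiver Hecke algebras are in \cite{HMSW}. What is new in Theorem \ref{Main} is that the $B$-algebra has no torsion at any prime. Our proof does not use the complex case.

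The injectivity in \cite{OA} comes from a comparison of Hilbert series. We instead produce the relations directly. Treating $\infty$ as an ordinary vertex, we write each relation in $H^*_T(X,\Z)$ as an integral combination of shuffle products along destabilizing filtrations. The same identity then holds between products of monopole operators, and these products visibly vanish in $B^\theta(\cA)$.

Several tools come from earlier work. Lemma \ref{gen} is an integral form of the generation theorem of Weekes \cite{We}. Lemma \ref{shuffle} is a form of the homomorphism from shuffle algebras to difference operators \cite{Ts,JN}. Section \ref{nilp} concerns the loop-nilpotent cohomological Hall algebra, studied by Jindal and Negu\c{t} \cite{JN}, and uses arguments from \cite{AB,Da,DM}. Section \ref{grass} is an integral counterpart of the constructions with stable sections in \cite{BT,OA,VV}.

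Section 2 contains the proofs of Theorems \ref{Hilb} and \ref{Main}. In the appendix we lift Theorem \ref{Main} to complex cobordism for generic $\theta$.

\section{Quiver varieties and Coulomb branches}

Coefficients are in $\Z$ unless stated otherwise, and $\theta$ is regular. We put $\cJ=\sum_{k>0}\cA_{-k}\cA_k$. It is a two-sided ideal of $\cA_0$, and $B^\theta(\cA)=\cA_0/\cJ$.

\subsection{Results of Braverman--Finkelberg--Nakajima}

Let $A$ index the standard basis of $\bigoplus_{i\in I}V_i$, and put $\tA=A\sqcup\{\infty\}$. The \emph{color} of an index is its vertex. Put $\mathbf{k}=H^*_T(\pt)=\Z[\epsilon_h,\hbar]$ and $\cP=\mathbf{k}[z_a\mid a\in A]$. Then $\Lambda=\cP^\fS$, where $\fS$ is the Weyl group of $G$. Coweights are elements $\lambda\in\Z^A$, and we set $z_\infty=\lambda_\infty=0$. The weights of $\bN$ have the form $\chi=z_b-z_a+\epsilon_h$, and the roots have the form $\alpha=z_b-z_a$. Both take the value $\lambda_b-\lambda_a$ on $\lambda$.

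Let $\cD=\bigoplus_\lambda\mathrm{Frac}(\cP)u^\lambda$ be the algebra of difference operators, with $u^\lambda f(z)=f(z+\lambda\hbar)u^\lambda$. Define
$$r_\lambda=\frac{\prod_\chi\prod_{\chi(\lambda)\leq k<0}(\chi+k\hbar)}{\prod_\alpha\prod_{0\leq k<\alpha(\lambda)}(\alpha+k\hbar)}.$$
For $S\subset\tA$, let $\omega_S=1_S$ if $\infty\notin S$, and $\omega_S=1_S-1_{\tA}$ if $\infty\in S$. We write $\theta(S)=\theta(\omega_S)$; this is the sum of $\theta_i$ over the colors $i$ of the elements of $S$. For $f\in\cP$ invariant under the stabilizer $\fS_S$, the \emph{monopole operator} is
$$M_S(f)=\sum_{\sigma\in\fS/\fS_S}\sigma(f\,r_{\omega_S}u^{\omega_S}).$$
In particular $M_{\tA}(f)=f$.

Let $\cO=\C[[t]]$, and let $\Gr$ be the affine Grassmannian of $G$. For $x=gG_\cO\in\Gr$ put $\bN(x)=g\bN_\cO$, and let $\cR=\{(x,s)\mid s\in\bN(x)\cap\bN_\cO\}$. The group $\C^\times$ acts by loop rotation, with weight $\hbar$ on $t$. (The convention of \cite{BFN1} differs by a shift of $\epsilon_h$ by $\hbar/2$.) The algebra $\cA$ is the union of the $G\times T$-equivariant Borel--Moore homology groups $\cA(Y)$ of $\cR|_Y$, where $Y$ runs over the closed finite unions of $G_\cO$-orbits. Pushing forward to the bundle with fibers $\bN(x)$ and applying the Thom isomorphism gives a map $\cA(Y)\to H^{G\times T}_*(Y)$. Localization writes the image of $a$ as $\sum a_\lambda u^\lambda$, where $u^\lambda$ is the class of the point $t^\lambda$.

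\begin{prop}[{\cite[\S\S5,6]{BFN1}, \cite[Appendix A]{BFN2}}]\label{BFN}
This defines an injective algebra homomorphism $\cA\to\cD^\fS$, whose image contains all $M_S(f)$. If $\lambda$ is maximal in the dominance order among the dominant coweights with $a_\lambda\neq0$, then $a_\lambda\in\cP^{\fS_\lambda}r_\lambda$.
\end{prop}

The references use complex coefficients, and the integral statement follows from them. Indeed, the integral homology of $\cR$ over the orbit of $t^\lambda$ is $\cP^{\fS_\lambda}$, which is even and free over $\Lambda$. So these groups are the graded pieces of a filtration of $\cA$, and $\cA$ is a subring of its complex form. A class that restricts to $f$ over an open orbit has coefficient $fr_\lambda$. The same filtration shows that $\cA$ commutes with change of the coefficient ring and of the torus.

\begin{lem}\label{gen}
Let $\lambda$ be dominant. List in any order, with multiplicity, the sets $\{a\in\tA\mid\lambda_a\geq k\}$, $k\in\Z$, other than $\emptyset$ and $\tA$, as $C_1,\ldots,C_p$. Every element of $\cP^{\fS_\lambda}r_\lambda$ is the coefficient of $u^\lambda$ in a sum of products
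$$fM_{C_1}(f_1)\cdots M_{C_p}(f_p),\qquad f\in\Lambda.$$
These products, with one order chosen for each $\lambda$, span $\cA$.
\end{lem}

\begin{proof}
The $\omega_{C_j}$ are dominant with sum $\lambda$, and no weight or root takes opposite signs on two of them. Hence every dominant coweight occurring in the product is at most $\lambda$. The coefficient of $u^\lambda$ is $r_\lambda f\prod_jf_j(z+\nu_j\hbar)$, where $\nu_j=\sum_{l<j}\omega_{C_l}$.

The rings $\Lambda$ and $\cP^{\fS_{C_j}}$ generate $\cP^{\fS_\lambda}$. To see this, fix a color and divide the series $\prod_a(1+yz_a)$ of two consecutive sets $\{\lambda_a\geq k\}$; this gives the elementary symmetric polynomials of a level set. So the first assertion holds modulo $\hbar$, and hence holds by the graded Nakayama lemma. The second follows from Proposition \ref{BFN} by induction on the dominance order.
\end{proof}

\begin{lem}\label{anti}
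Suppose $\theta(S)=0$. If $M_S(f)\in\cJ$ for all $f$, then $M_{\tA\setminus S}(f)\in\cJ$ for all $f$.
\end{lem}

\begin{proof}
Put $c_\lambda=r_{-\lambda}(z+\lambda\hbar)/r_\lambda(z)$. It is the product, over all weights and roots $\beta$, of the rising factorials $\beta(\beta+\hbar)\cdots(\beta+(n-1)\hbar)$ with $n=\beta(\lambda)$. For $n<0$ this means $1/((\beta-\hbar)\cdots(\beta+n\hbar))$. Therefore $c_{\lambda+\nu}(z)=c_\lambda(z)c_\nu(z+\lambda\hbar)$, and $fu^\lambda\mapsto u^{-\lambda}c_\lambda f$ is an anti-automorphism of $\cD$. It sends $M_S(f)$ to $M_{\tA\setminus S}(f(z-\omega_S\hbar))$. By Lemma \ref{gen} it preserves $\cA$. Since it reverses both the grading and the order of products, it preserves $\cJ$.
\end{proof}

\subsection{Shuffle products}

For $S\subset\tA$, let $V_S$ be the span of the corresponding basis vectors. Let $G_S$ be its group of color preserving automorphisms; this has a factor $\mathrm{GL}(V_\infty)$ if $\infty\in S$. Define $\fg_S$, $\bN_S$, $\bM_S$ and $\mu_S$ accordingly, and put
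$$\Lambda_S=H^*_{G_S\times T}(\pt),\qquad\V_S=\fg_St^{-1}\oplus\bM_S.$$
The factor $t^{-1}$ records the weight $-\hbar$. In $\Lambda_S$ we treat $z_\infty$ as a variable, and we set it to zero when forming $M_S(f)$. Note that $\cP^{\fS_S}=\Lambda\cdot\Lambda_S$.

Let $\bS=(S_1,\ldots,S_p)$ be an ordered partition of $S$, and write $j(a)=j$ for $a\in S_j$. Let $P_\bS\subset G_S$ be the stabilizer of the flag of subspaces $V_{S_j\cup\cdots\cup S_p}$. Let $\mathfrak{n}_\bS$ be the nilradical of its Lie algebra, and let $\bM_\bS\subset\bM_S$ consist of the representations preserving the flag. The variety
$$\Gamma_\bS=G_S\times_{P_\bS}(\mathfrak{n}_\bS t^{-1}\oplus\bM_\bS)$$
maps properly to $\V_S$. For $g\in\Lambda_{S_1}\otimes_{\mathbf{k}}\cdots\otimes_{\mathbf{k}}\Lambda_{S_p}$, let $\Sh_\bS(g)\in\Lambda_S$ be the pushforward of $g\cap[\Gamma_\bS]$. By localization, it is the sum over cosets of the Weyl group of the translates of
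\begin{equation}\label{sh}
\pm g\prod_{j(b)<j(a)}(z_b-z_a+\epsilon_h)\prod_{j(b)>j(a)}(z_b-z_a+\epsilon_h-\hbar)\cdot\frac{\prod_{j(a)\leq j(b)}(z_a-z_b-\hbar)}{\prod_{j(a)<j(b)}(z_a-z_b)}.
\end{equation}
The first two products run over the weights of $\bN_S$, and the last two over pairs of the same color. The sign depends only on $\bS$. We call $\bS$ \emph{destabilizing} if $\theta(S_1\cup\cdots\cup S_j)<0$ for some $j$.

\begin{lem}\label{shuffle}
Let $\theta(S)=0$ and $f\in\Lambda_S$. If $\Sh_{(S)}(f)$ is a sum of elements $\Sh_\bS(g)$ with $\bS$ destabilizing, then $M_S(f)\in\cJ$.
\end{lem}

\begin{proof}
Consider any $\bS$ and $g=f_1\cdots f_p$ with $f_j\in\Lambda_{S_j}$. Put $f_j'=f_j(z+\hbar)$ if $\infty\in S_1\cup\cdots\cup S_{j-1}$, and $f'_j=f_j$ otherwise. Let
$$\Pi=M_{S_1}(f'_1)\cdots M_{S_p}(f'_p).$$
If $\bS$ is destabilizing, then $\Pi\in\cJ$. So it suffices to show that $\pm\Pi$ is obtained from $\Sh_\bS(g)$ by an additive rule that does not depend on $\bS$.

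The terms of $\Pi$ are indexed by sequences of sets $S'_j\in\fS\cdot S_j$. Such a term is a multiple of $u^{\nu-\nu_\infty}$, where $\nu=\sum_j1_{S'_j}$. Fix $\nu\in\mathbb{N}^{\tA}$ with the same sum as $1_S$ in each color, and consider the \emph{boxes} $(a,k)$ with $0\leq k<\nu_a$. Substitute $x_{a,k}=z_a+k\hbar$, with $z_\infty=0$, for the variables of $\Sh_\bS(g)$. The values of each color are distinct, so we may substitute term by term.

A term corresponds to a distribution $j$ of the boxes into $p$ blocks. It contains a factor $x_{a,k+1}-x_{a,k}-\hbar=0$ unless $j(a,k)<j(a,k+1)$ for all $a$ and $k$. The remaining distributions correspond bijectively to the sequences $(S'_j)$ with the given $\nu$.

Fix one of them, a box $(a,k)$ in block $j$, and an index $b\in\tA$. Let $n$ be the number of boxes $(b,l)$ in earlier blocks, and put $\delta=1_{S'_j}(b)$. For an arrow $h$ from the color of $a$ to that of $b$, put $\phi(l)=z_b+l\hbar-x_{a,k}+\epsilon_h$. If $a$ and $b$ have the same color, put $\psi(l)=x_{a,k}-z_b-l\hbar$. The factors of \eqref{sh} with $(a,k)$ in the role of $a$ and some $(b,l)$ in the role of $b$ are
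\begin{align*}
\prod_{0\leq l<n}\phi(l)\prod_{n+\delta\leq l<\nu_b}\phi(l-1)&=\phi(n-1)^{1-\delta}\cdot\frac{\prod_{0\leq l<\nu_b}\phi(l-1)}{\phi(-1)},\\
\prod_{n\leq l<\nu_b}\psi(l+1)\Big/\prod_{n+\delta\leq l<\nu_b}\psi(l)&=\psi(n)^{\delta-1}\cdot\psi(\nu_b).
\end{align*}
The first factors on the right are the contribution of the pair $(a,b)$ to $r_{\omega_{S'_j}}$, once it has been moved to the left of the shift operators of $S'_1,\ldots,S'_{j-1}$. The same move turns $f'_j$ into $f_j$ evaluated on block $j$. The second factors on the right are nonzero and do not depend on the distribution. Hence the coefficient of $u^{\nu-\nu_\infty}$ in $\Pi$ is $\pm\Sh_\bS(g)(x)$ times a rational function depending only on $\nu$, with the sign of \eqref{sh}.
\end{proof}

\subsection{Nilpotent endomorphisms}\label{nilp}

We use two facts about a function $W$ with values in $\C$. First, a closed half-space has no Borel--Moore homology. So if $W$ is linear on the fibers of a vector bundle, then $\{\re W\geq0\}$ has the same Borel--Moore homology as the union of the fibers on which $W$ vanishes. This is \emph{dimensional reduction}; compare \cite{Da}. In particular, for a quadratic form of even rank, the Borel--Moore homology of $\{\re W\geq0\}$ has rank one and is generated by a maximal isotropic subspace. By Witt's theorem, any such subspace is a generator.

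Second, the vanishing cycle functor
$$\varphi_W\cF=(R\Gamma_{\{\re W\geq0\}}\cF)|_{W=0}$$
commutes with proper direct image and smooth inverse image \cite{KS}. It vanishes at a point near which the space is a product with $\C$, the function $W$ is the projection to $\C$, and $\cF$ is pulled back from the other factor.

Fix $S$ with $\theta(S)=0$, and write $\V=\V_S$. This is the representation space of the doubled quiver with an extra loop $\xi$ at each vertex. Let $\V^{ss}$ be its $\theta$-semistable locus. The function
$$W(\xi,m)=\langle\mu_S(m),\xi\rangle=\langle n^*,\xi n\rangle,\qquad m=(n,n^*),$$
is $G_S\times T$-invariant. Put
$$Z=\{(\xi,m)\in\V\mid\xi\text{ is nilpotent},\ \re W(\xi,m)\geq0\}.$$
For an invariant locally closed set $U\subset\V$, let $\cH(U)$ be the $G_S\times T$-equivariant Borel--Moore homology of $U\cap Z$. If $U$ is smooth, this is the equivariant cohomology of $U$ with supports in $Z$. Since $W$ vanishes on $\Gamma_\bS$, we obtain classes $g\cap[\Gamma_\bS]\in\cH(\V)$. The next three lemmas hold, with the same proofs, for $\mathbb{F}_p$-coefficients and with $T$ omitted.

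\begin{lem}\label{span}
The classes $g\cap[\Gamma_\bS]$ span $\cH(\V)$.
\end{lem}

\begin{proof}
Let $O$ be a nilpotent orbit. Choose $\xi\in O$ and $\bS$ so that the flag of $\bS$ is $V_S\supset\xi V_S\supset\xi^2V_S\supset\cdots$. Then $G_S\times_{P_\bS}\mathfrak{n}_\bS$ maps onto $\overline{O}$, isomorphically over $O$. By induction on orbits, it suffices to show that the classes $g\cap[\Gamma_\bS]$ span $\cH(O\times\bM_S)$. This group is the $C$-equivariant Borel--Moore homology of $\{m\mid\re W(\xi,m)\geq0\}$, where $C\subset G_S\times T$ is the stabilizer of $\xi$. The class $[\Gamma_\bS]$ restricts to $[\bM_\bS]$.

The quadratic form $W(\xi,\cdot)$ has the maximal isotropic subspace $\bN_S^\xi\oplus\bN_S^\vee$, where $\bN^\xi_S$ is the kernel of $\xi$. The usual formula for homomorphisms between nilpotent $\C[\xi]$-modules gives $\dim\bN_S^\xi=\sum_j\dim\bN_{S_j}$. On the other hand, $\dim\bM_\bS=\dim\bN_S+\sum_j\dim\bN_{S_j}$. Thus $\bM_\bS$ is also maximal isotropic, and its class generates the group over $H^*_C(\pt)$.

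The reductive quotient of $C$ is $T\times\prod_{i,l}\mathrm{GL}(U_{i,l})$, where $U_{i,l}$ is the multiplicity space of the Jordan blocks of size $l$ at the vertex $i$. Up to a twist by a multiple of $\hbar$, the $j$-th graded piece of the flag at $i$ is $\bigoplus_{l\geq j}U_{i,l}$. The Chern classes of these pieces generate $H^*_C(\pt)$ over $\mathbf{k}$. Hence every element of $H^*_C(\pt)$ is the restriction of some $g$.
\end{proof}

\begin{lem}\label{AB}
The restriction $\cH(\V)\to\cH(\V^{ss})$ is surjective. Each element of its kernel is a sum of classes $g\cap[\Gamma_\bS]$ with $\bS$ destabilizing.
\end{lem}

\begin{proof}
We use the Harder--Narasimhan stratification \cite{Re} for the slope $\theta\cdot d/\sum_id_i$. The strata can be ordered so that their successive unions are open, starting with $\V^{ss}$. For an ordered partition $\bS$, let $\V_\bS\subset\V$ be the subspace preserving the flag, and let $\mathrm{pr}:\V_\bS\to\V^\bS=\prod_j\V_{S_j}$ be the projection. Each stratum has the form
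$$\Sigma=G_S\times_{P_\bS}\mathrm{pr}^{-1}(\V^{\bS,ss}),\qquad\V^{\bS,ss}=\prod_j\V_{S_j}^{ss},$$
where the slopes of $S_1,\ldots,S_p$ increase strictly and semistability refers to the slope. The proper map $G_S\times_{P_\bS}\V_\bS\to\overline{\Sigma}$ is an isomorphism over $\Sigma$. Since $Z$ is defined by invariant functions, $Z\cap\V_\bS=\mathrm{pr}^{-1}(Z\cap\V^\bS)$. Hence $\cH(\Sigma)\cong\cH(\V^{\bS,ss})$, where the latter group is equivariant for $\prod_jG_{S_j}\times T$.

Following \cite[\S13]{AB}, we check that the Euler class of the normal bundle of $\Sigma$ acts injectively on this group. By the projective bundle theorem, we may pass to a maximal torus. Write it as $(\C^\times)^p\times T'$, where $(\C^\times)^p$ acts by scalars on the $V_{S_j}$ and hence trivially on $\V^\bS$. The group becomes $H'[y_1,\ldots,y_p]$, where $H'$ is the $T'$-equivariant cohomology with supports. The Euler class is a product of factors $y_j-y_k$ with $j\neq k$, plus terms that raise the degree in $H'$. Multiplication by $y_j-y_k$ is injective on $H'[y_1,\ldots,y_p]$, so the claim follows by taking terms of lowest degree in $H'$.

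Let $U$ be an open union of strata in which $\Sigma$ is closed. The composite of the Gysin map $\cH(\Sigma)\to\cH(U)$ with restriction to $\Sigma$ is multiplication by the Euler class. So the Gysin map is injective, and $\cH(U)\to\cH(U\setminus\Sigma)$ is surjective. This proves the first assertion. Applied to the product stratification of $\V^\bS$, the same argument shows that $\cH(\V^\bS)\to\cH(\V^{\bS,ss})$ is surjective.

The kernel in the lemma is the image of $\cH(\V\setminus\V^{ss})$. By the last surjectivity, every class on a stratum $\Sigma$ extends to $G_S\times_{P_\bS}\V_\bS$. Subtracting such extensions one stratum at a time, we see that the kernel is spanned by classes pushed forward from these varieties, with $p\geq2$. Each comes from an element of $\cH(\V^\bS)$. Now $\V^\bS$ is the space $\V$ for a disjoint union of $p$ copies of the quiver, so Lemma \ref{span} applies to it. It expresses our classes as sums of classes $g\cap[\Gamma_{\bS'}]$ with $\bS'$ refining $\bS$. These $\bS'$ are destabilizing, because $\theta(S_1)<0$.
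\end{proof}

\begin{lem}\label{contract}
Let $K$ be the set of critical points $(\xi,m)\in\V^{ss}$ of $W$ with $\xi$ nilpotent. There is an isomorphism of $\Lambda_S$-modules
$$\cH(\V^{ss})\cong H^*_{K,\,G_S\times T}(\V^{ss},\varphi_W\Z),$$
where the right side is equivariant cohomology with supports in $K$.
\end{lem}

\begin{proof}
As in \cite{DM}, we approximate the quotient by framed moduli spaces. Let $U_l\subset\V^{ss}\times V_S^{\oplus l}$ be the open set where the $l$ vectors lie in no proper subrepresentation with $\theta\cdot\dim=0$. By \cite{ER}, the group $G_S$ acts freely on $U_l$, and $\mathbb{X}=U_l/G_S$ is projective over $\V/\!\!/G_S$. The complement of $U_l$ has fiberwise codimension tending to infinity with $l$. So in any fixed degree we may compute both sides $T$-equivariantly on $\mathbb{X}$.

Let $\varpi:\mathbb{X}\to\fg_S/\!\!/G_S$ be the natural map. Scaling $m$ by positive real numbers contracts $\V/\!\!/G_S$ onto $\fg_S/\!\!/G_S$. Let $\mathbb{X}_0\subset W^{-1}(0)$ be the preimage of this fixed locus. By proper base change and the contraction lemma \cite[Proposition 3.7.5]{KS}, we have $R\varpi_*\cF\cong R\varpi_*(\cF|_{\mathbb{X}_0})$ for every scaling equivariant complex $\cF$. The complexes $R\Gamma_{\{\re W\geq0\}}\Z$ and $\varphi_W\Z$ agree on $\mathbb{X}_0$. So the natural map between them becomes an isomorphism after applying $R\varpi_*$. Now take equivariant cohomology with supports in $0\in\fg_S/\!\!/G_S$, and use that $\varphi_W\Z$ is supported on the critical locus.
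\end{proof}

\begin{prop}\label{key}
Let $\theta(S)=0$. If $f\in\Lambda_S$ restricts to zero in $H^*_{G_S\times T}(\mu_S^{-1}(0)^{ss})$, then $M_S(f)\in\cJ$.
\end{prop}

\begin{proof}
If $(\xi,m)\in K$, then $\mu_S(m)=0$ and $\xi$ is an endomorphism of $m$. So $\xi$ preserves the Harder--Narasimhan filtration of $m$, and $m$ must be semistable. We obtain an equivariant map $K\to\mu_S^{-1}(0)^{ss}$, and therefore $f$ vanishes in $H^*_{G_S\times T}(K)$. By Lemma \ref{contract}, $f$ annihilates $\cH(\V^{ss})$. By Lemma \ref{AB}, $f\cap[\Gamma_{(S)}]$ is a sum of classes $g\cap[\Gamma_\bS]$ with $\bS$ destabilizing. Push this identity forward to $\V$ and apply Lemma \ref{shuffle}.
\end{proof}

We record one local computation. The group $G$ acts freely on $\bM^{st}$, so $\mu$ is a submersion there. Hence on $\fg t^{-1}\times\bM^{st}$ we have $W=\sum\xi_i\mu_i$ in local coordinates, and $\{\xi=0\}$ is maximal isotropic. It follows that $\varphi_W\Z$ is a constant sheaf of rank one on $\{0\}\times\mu^{-1}(0)^{st}$, placed in even degree. Moreover,
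\begin{equation}\label{thom}
H^*_T(X)\xrightarrow{\ \sim\ }H^*_{G\times T}(\fg t^{-1}\times\bM^{st},\varphi_W\Z),\qquad c\mapsto c\cdot[\{0\}\times\bM^{st}].
\end{equation}

\begin{cor}\label{free}
The group $H^*(X)$ is even and free. The module $H^*_T(X)$ is free of finite rank over $\mathbf{k}$, and $\kappa$ is surjective.
\end{cor}

\begin{proof}
Take $S=\tA$ and $\mathbb{F}_p$-coefficients, and omit $T$. By Lemmas \ref{span} and \ref{AB}, $\cH(\V^{ss})$ is even. We have $\fg_S=\C\cdot\mathrm{id}\oplus\fg$, and $W$ does not depend on the first summand. By regularity, the semistable critical locus is $\C\cdot\mathrm{id}\times\mu^{-1}(0)^{st}$. Lemma \ref{contract} and the local computation identify $\cH(\V^{ss})$ with $H^*(X\times B\C^\times,\mathbb{F}_p)$, up to an even shift. Thus $H^{\mathrm{odd}}(X,\mathbb{F}_p)=0$ for every $p$, which gives the first assertion.

A small perturbation of $\theta$ makes $\theta(S)\neq0$ for all $\emptyset\neq S\subsetneq\tA$, and does not change $X$. For such $\theta$, McGerty and Nevins proved that $H^*_G(\pt,\Z)\to H^*(X,\Z)$ is surjective \cite[Theorem 1.2]{MN}. The remaining assertions follow from the Leray--Hirsch theorem.
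\end{proof}

\subsection{Stable sections over the affine Grassmannian}\label{grass}

\begin{prop}\label{converse}
We have $\Lambda\cap\cJ\subset\ker\kappa$.
\end{prop}

\begin{proof}
Let $f\in\Lambda\cap\cJ$. By Lemma \ref{gen}, we can write $f=\sum_ia_ib_i$, where $a_i\in\cA(Y_i)$, the degree $\theta$ is a negative constant on $Y_i$, and $b_i$ is a product of monopole operators. Only finitely many closed sets $Y\subset\Gr$ will occur below. Fix $k\geq1$ such that $t^k\bN_\cO\subset\bN(x)\subset t^{-k}\bN_\cO$ on all of them.

\emph{A restriction map.} Consider the $G\times T$-module
$$\U=t^{-k}\bN_\cO/t^k\bN_\cO\oplus\bN^\vee_\cO/t^k\bN^\vee_\cO,$$
with the invariant function $W(s,s^*)=\mathrm{Res}\,\langle s^*,s\rangle dt$. Let $\U^{st}$ be the open set where the $t^0$-coefficient $(s_0,s^*_0)\in\bM$ is stable. Let $\E_Y\subset Y\times\U$ be the vector bundle over $Y$ defined by $s\in\bN(x)$. Let $\cF_Y$ be the direct image of its dualizing complex $\omega$ under the proper map $\E_Y\to\U$.

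Dimensional reduction along $s^*$ identifies the equivariant cohomology of $\cF_Y$ with supports in $\{\re W\geq0\}$ with $\cA(Y)$. Forgetting supports gives the injection $\cA(Y)\to H^{G\times T}_*(Y)$ of Proposition \ref{BFN}. Restricting instead to $\U^{st}\cap W^{-1}(0)$ gives a left $\Lambda$-linear map
$$\rho_Y:\cA(Y)\longrightarrow H^*_{G\times T}(\U^{st},\varphi_W\cF_Y)=H^*_{G\times T}(\E_Y^{st},\varphi_W\omega).$$
Both maps are natural with respect to morphisms between the complexes $\cF_Y$.

\emph{Monopole operators.} Let $\tilde Y$ consist of the pairs $(x,x')$ with $x\in Y$ and $x'$ in relative position $\omega_S$ to $x$. It is a bundle over $Y$ whose fibers are products of Grassmannians. Let $Y'$ contain its second projection. Over $\tilde Y$ we have the vector bundle $\tilde\E$ defined by $s\in\bN(x)\cap\bN(x')$. The map $\tilde\E\to\E_Y$ is a regular embedding followed by a smooth proper map, and $\tilde\E\to\E_{Y'}$ is proper. An element $g\in\cP^{\fS_S}$ defines a characteristic class on $\tilde Y$. Gysin pullback, multiplication by this class and pushforward give a morphism from $\cF_Y$ to a shift of $\cF_{Y'}$.

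On $H_*^{G\times T}(Y)$, this morphism acts by pullback to $\tilde Y$, multiplication by $g$ and by the Euler class of $\bN(x')/(\bN(x)\cap\bN(x'))$, and pushforward. By localization, it sends $u^\lambda$ to $u^\lambda M_S(g)$. Hence it acts on $\cA(Y)$ as right multiplication by $M_S(g)$. By naturality,
\begin{equation}\label{ideal}
\rho_Y(a)=0\quad\Longrightarrow\quad\rho_{Y'}(aM_S(g))=0.
\end{equation}

\emph{Supports.} The complex $\varphi_W\omega$ vanishes wherever $W$ has nonzero differential along the fiber of $\E_Y\to Y$. So at a point $(x,s,s^*)$ of its support, with $x=gt^\lambda G_\cO$ and $g\in G_\cO$, we have
$$g^{-1}(s,s^*)\in\bM_\cO\cap t^\lambda\bM_\cO.$$
Consequently, for each $l$, the basis vectors with $\lambda_a<l$ span a subrepresentation of $g(0)^{-1}(s_0,s_0^*)$. If this representation is stable, then the sets $C_j$ of Lemma \ref{gen} satisfy $\theta(C_j)>0$. Thus either $\lambda=0$ or $\theta(\lambda)>0$.

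It follows that $\rho_{Y_i}=0$. By \eqref{ideal}, we get $f\rho_Y(1)=\rho_Y(f)=0$ for some $Y$ of degree zero containing the base point $x_0$. For this $Y$, the complex $\varphi_W\omega$ on $\E^{st}_Y$ is supported over $x_0$.

\emph{Comparison with $X$.} Let $Y^\circ\subset Y$ be the intersection with the big cell. Its points are $gx_0$ for a unique $g=1+\xi t^{-1}+\cdots\in G(\C[t^{-1}])$. The map $(g,n,n^*)\mapsto(gx_0,gn,n^*)$ embeds $Y^\circ\times\bM$ as an invariant subbundle of $\E_Y|_{Y^\circ}$. On this subbundle we have $(s_0,s^*_0)=(n,n^*)$ and $W=\langle n^*,\xi n\rangle$. Gysin restriction therefore sends $H^*_{G\times T}(\E^{st}_Y,\varphi_W\omega)$ to the cohomology of $\varphi_W\omega$ on $Y^\circ\times\bM^{st}$ with supports in $\{x_0\}\times\bM^{st}$.

The map $Y^\circ\times\bM^{st}\to\fg t^{-1}\times\bM^{st}$, $(g,m)\mapsto(\xi,m)$, respects $W$ and is proper on these supports. So we can push forward along it. The composite is $\Lambda$-linear, and it sends $\rho_Y(1)$, the class of the fiber over $x_0$, to $[\{0\}\times\bM^{st}]$. Hence $f\cdot[\{0\}\times\bM^{st}]=0$, and $\kappa(f)=0$ by \eqref{thom}.
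\end{proof}

\subsection{Proofs of Theorems \ref{Main} and \ref{Hilb}}

\begin{lem}\label{wall}
If $\emptyset\neq S\subsetneq\tA$ and $\theta(S)=0$, then $M_S(f)\in\cJ$ for all $f$.
\end{lem}

\begin{proof}
Suppose that both $\mu_S^{-1}(0)$ and $\mu_{\tA\setminus S}^{-1}(0)$ had semistable points. Their direct sum would be a semistable point of $\mu^{-1}(0)$ that is not stable, contrary to regularity. By Lemma \ref{anti}, we may therefore assume that $\mu_S^{-1}(0)^{ss}$ is empty. Then Proposition \ref{key} applies to every $f\in\Lambda_S$, and $\cP^{\fS_S}=\Lambda\cdot\Lambda_S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\lambda\neq0$ be dominant with $\theta(\lambda)=0$. Order the sets of Lemma \ref{gen} so that $\theta(C_1)\leq\cdots\leq\theta(C_p)$. These numbers have sum zero. If $\theta(C_1)<0$, the corresponding products lie in $\cJ$ by definition. Otherwise $\theta(C_1)=0$, and they lie in $\cJ$ by Lemma \ref{wall}. Thus $\cA_0=\Lambda+\cJ$, and $\Lambda\to B^\theta(\cA)$ is surjective with kernel $\Lambda\cap\cJ$.

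By Proposition \ref{converse}, this kernel is contained in $\ker\kappa$. Conversely, let $f\in\ker\kappa$. Its pullback along $G_{\tA}\to G_{\tA}/\C^\times=G$ is $f(z_a-z_\infty)\in\Lambda_{\tA}$. This class vanishes on $\mu_{\tA}^{-1}(0)^{ss}=\mu^{-1}(0)^{st}$. Proposition \ref{key} with $S=\tA$ gives $f=M_{\tA}(f)\in\cJ$.

Corollary \ref{free} gives the surjectivity of $\kappa$ and the freeness. It also shows that $H^*_T(X)$ commutes with change of the coefficient ring and of the torus. The same is true of $\cA$, and forming the $B$-algebra commutes with base change over $\mathbf{k}$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hilb}]
Take the quiver with one vertex and one loop, with $v=n$, $w=r$ and $\theta=-1$. Then $\theta$ is regular, and $X$ is the moduli space in the statement; for $r=1$ it is $\Hilb^n(\C^2)$. Let $\bar\cA$ be the specialization of $\cA$ at $\hbar=\epsilon_h=0$. Put $C=\Z[x,y,z]/(xy-z^r)$, and embed $C^{\otimes n}$ in $\Z[z_a,u_a^{\pm1}]$ by $x_a=u_a$ and $y_a=z_a^ru_a^{-1}$.

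By Lemma \ref{gen}, the denominators of elements of $\cA$ are products of factors $\alpha+k\hbar$. So we can specialize their coefficients. The weights of the loop then cancel the roots up to sign, and $r_\lambda u^\lambda$ becomes $\pm e^\lambda$, where
$$e^\lambda=\prod_{\lambda_a>0}x_a^{\lambda_a}\prod_{\lambda_a<0}y_a^{-\lambda_a}.$$
Since the monopole operators generate $\cA$, we obtain a homomorphism $\bar\cA\to(C^{\otimes n})^{\fS_n}$.

We have $C^{\otimes n}=\bigoplus_\lambda\Z[z_1,\ldots,z_n]e^\lambda$. Hence the target is the direct sum, over dominant $\lambda$, of the groups $\Z[z_1,\ldots,z_n]^{\fS_\lambda}$. These are also the graded pieces of $\bar\cA$. By Proposition \ref{BFN} and Lemma \ref{gen}, the homomorphism is triangular with diagonal entries $\pm1$, so it is an isomorphism. As $\fS_n$ permutes a $\Z$-basis of $C^{\otimes n}$, taking invariants commutes with tensoring by $R$.

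Up to sign, the grading by $\theta$ is the grading by $\mathbb{T}$-weights. Theorem \ref{Main} for the trivial torus now identifies $H^*(X,R)$ with the coordinate ring of the fixed point scheme, as quotients of $R[z_1,\ldots,z_n]^{\fS_n}$. The $z_a$ are the Chern roots of the tautological bundle, which gives the assertions about Chern classes and degrees.
\end{proof}

\appendix

\section{Complex cobordism}

In this appendix $\theta$ is \emph{generic}, that is, $\theta(S)\neq0$ for $\emptyset\neq S\subsetneq\tA$. Let $\mathbb{L}=MU^*(\pt)$. Let $\cP_{MU}$ be the complex cobordism ring of the classifying space of the diagonal torus of $G\times T$, and write $[\chi]$ for the first Chern class of a character $\chi$. Then $\cP_{MU}$ is a graded power series ring over $\mathbb{L}$ in the classes of any basis of the character lattice. Put $\Lambda_{MU}=\cP_{MU}^\fS=MU^*(B(G\times T))$.

The substitution $z\mapsto z+\lambda\hbar$ on characters acts on $\cP_{MU}$. Replace each linear factor $\beta$ of $r_\lambda$ by $[\beta]$ to obtain $r^{MU}_\lambda$, and hence operators $M^{MU}_S(f)$ for $f\in\cP_{MU}^{\fS_S}$. In view of Lemma \ref{gen}, we \emph{define} $\cA_{MU}$ to be the algebra of difference operators they generate. We define $\cJ_{MU}$ as before. We write $MU_T^*$ for Borel equivariant cobordism.

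\begin{thm}
The maps $\Lambda_{MU}\to B^\theta(\cA_{MU})$ and $\kappa_{MU}:\Lambda_{MU}\to MU^*_T(X)$ are surjective and have the same kernel. In particular,
$$MU^*_T(X)\cong B^\theta(\cA_{MU}).$$
\end{thm}

\begin{proof}
For a graded group $H$, let $\hat H$ be the graded completion of $H\otimes\mathbb{L}\otimes\mathbb{Q}$. The Chern--Dold character embeds $\cP_{MU}$ in $\hat\cP$, and sends $[\chi]$ to $\chi$ times a unit. So $M^{MU}_S(f)=M_S(f\eta)$ for a unit $\eta\in\hat\cP^{\fS_S}$; compare the Riemann--Roch isomorphism of \cite{DK}.

Each $\cP^{\fS_\lambda}$ is finite free over $\Lambda$. Hence $\hat\cA=\hat\Lambda\otimes_\Lambda\cA$ embeds in the difference operators over $\mathrm{Frac}(\hat\cP)$, and it contains every $M_S(f)$ with $f\in\hat\cP^{\fS_S}$. Since $M_S(f)g=M_S(f\,g(z+\omega_S\hbar))$ for $g\in\hat\Lambda$, we have $\cA\hat\Lambda\subset\hat\Lambda\cA$. Therefore $\cA_{MU}\subset\hat\cA$ and $\cJ_{MU}\subset\hat\Lambda\cJ$.

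The $\Lambda$-linear map $\cA_0\to H^*_T(X)$ of Theorem \ref{Main} extends to a map $\hat\cA_0\to\hat H^*_T(X)$ that kills $\hat\Lambda\cJ$. By Corollary \ref{free}, the Atiyah--Hirzebruch spectral sequence of $MU_T^*(X)$ degenerates, and $MU^*_T(X)$ embeds in $\hat H^*_T(X)$. Thus
\begin{equation}\label{incl}
\Lambda_{MU}\cap\cJ_{MU}\subset\ker\kappa_{MU}.
\end{equation}

Next we construct a basis of $\cA_{MU}$. Since $\cA_{MU}\subset\hat\cA$, a leading coefficient of an element of $\cA_{MU}$ has the form $gr^{MU}_\lambda$ with $g\in\hat\cP^{\fS_\lambda}$. Clearing denominators shows that $g\prod_j[\beta_j]\in\cP_{MU}$ for certain primitive characters $\beta_j$. Each $[\beta_j]$ is part of a coordinate system, both for $\cP_{MU}$ and for $\hat\cP$. Hence $g\in\cP_{MU}$.

By Lemma \ref{gen}, we can choose a $\Lambda$-basis of $\cA$ consisting of $1$ and of sums of products with $\theta(C_1)\leq\cdots\leq\theta(C_p)$. We choose it so that the leading coefficients give a homogeneous basis of each $\cP^{\fS_\lambda}$. Lift these sums of products to $\cA_{MU}$. By completeness, their leading coefficients give a $\Lambda_{MU}$-basis of each $\cP^{\fS_\lambda}_{MU}$. By the previous paragraph, the lifts form a $\Lambda_{MU}$-basis of $\cA_{MU}$. As $\theta$ is generic, all basis elements of $\theta$-degree zero other than $1$ lie in $\cJ_{MU}$. So $\Lambda_{MU}\to B^\theta(\cA_{MU})$ is surjective.

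The augmentation $\mathbb{L}\to\Z$ induces a surjection $\cA_{MU}\to\cA$ that maps $\cJ_{MU}$ onto $\cJ$. Let $f_1,\ldots,f_l$ be homogeneous generators of $\ker\kappa$. They lie in $\cJ$ by Theorem \ref{Main}, so they lift to $\cJ_{MU}$. The coefficient $\tilde f_i$ of the basis element $1$ in such a lift lies in $\Lambda_{MU}\cap\cJ_{MU}$ and reduces to $f_i$. We may take it homogeneous.

Finally, the Atiyah--Hirzebruch filtrations on the source and target of $\kappa_{MU}$ are complete and separated, and the associated graded map is $\kappa\otimes\mathrm{id}_{\mathbb{L}}$. This map is surjective, and its kernel is generated by the $f_i$. By \eqref{incl} and successive approximation, $\kappa_{MU}$ is surjective and its kernel is generated by the $\tilde f_i$. So \eqref{incl} is an equality.
\end{proof}

Let $E$ be any complex oriented multiplicative cohomology theory. By the Leray--Hirsch theorem, base change along $MU^*(BT)\to E^*(BT)$ gives the corresponding isomorphism for the Borel equivariant $E$-cohomology of $X$. For $K$-theory this is a statement about the completion at the augmentation ideal. We do not treat the uncompleted integral $K$-theory here.

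\end{document}
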